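# Critical cone points of Brownian motion: a capacity criterion for the exceptional directions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burdzy proved in 1985 that Brownian motion in $\mathbb R^d$ has one-sided cone points of half-angle $\alpha$ if $\cos\alpha<1/\sqrt d$, and has none if $\cos\alpha>1/\sqrt d$. In the critical case, Le Gall and Meyre showed that there are none in the plane. We show that they exist in every dimension $d\ge3$. More generally, for critical one-sided and two-sided circular cones, the probability of a cone point with direction in a compact set $E$ is comparable to the Riesz 1-capacity of $E$. This determines exactly which compact sets can contain the normal of a cut hyperplane. It also shows that, for $d\ge3$, the directions in which Brownian motion has a point of increase form a set of Hausdorff dimension $d-2$.

## 1. Introduction

Let $B$ be Brownian motion in $\mathbb R^d$, $d\ge2$, and let $\mathbb S$ be the unit sphere. For $u\in\mathbb S$ and $0<\varphi<\pi$ put
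$$\Gamma(u,\varphi)=\{x\ne0:\angle(x,u)<\varphi\}.$$
Define $p(\varphi)>0$ by requiring that $p(p+d-2)$ be the first Dirichlet eigenvalue of the cap $\Gamma(u,\varphi)\cap\mathbb S$. By convention, $\Gamma(u,\pi)=\mathbb R^d$ and $p(\pi)=0$.

Fix $\alpha\in(0,\pi)$ and $\beta\in(0,\pi]$. For $w=(u,v)\in\mathbb S\times\mathbb S$, call $t\in(a,b)$ a **$w$-cone time on $[a,b]$** if
$$B_t-B_s\in\overline\Gamma(u,\alpha)\quad(a\le s\le t),\qquad B_s-B_t\in\overline\Gamma(v,\beta)\quad(t\le s\le b).$$
Call it **strict** if the same holds with the open cones for $s\ne t$. We study the critical case
$$p(\alpha)+p(\beta)=2,\tag{1.1}$$
where the exponents do not decide whether cone times exist. There are two classical examples.

* **One-sided cone points:** $\beta=\pi$ and $\cos\alpha=1/\sqrt d$. Here $p(\alpha)=2$, because $d\langle x,u\rangle^2-|x|^2$ is harmonic.
* **Cut hyperplanes:** $\alpha=\beta=\pi/2$ and $u=v$. Here a cone time is a point of increase of $\langle B,u\rangle$.

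### Previous results

Burdzy [4] settled the existence of one-sided cone points for all noncritical angles, in all dimensions. Le Gall and Meyre [9] proved that in the plane there are no critical ones, in any direction.

Dvoretzky, Erdős and Kakutani [5] proved that a fixed projection has no point of increase. Bass and Burdzy [2], answering a question of Taylor, proved that planar Brownian motion has no cut line in any direction. Their memoir also contains the existence of cut hyperplanes for $d\ge3$, which as I recall is due to Pemantle.

Gao, Li, Liu and Qian [7] give a recent account of these results and settle several other critical problems. To my knowledge, Burdzy's critical case has remained open for $d\ge3$. I also know of no hitting criterion or dimension formula for the exceptional directions, even for cut hyperplanes.

### New results

If $\beta<\pi$, let $\Theta$ be the set of $(u,v)$ with $\Gamma(u,\alpha)\cap\Gamma(v,\beta)\neq\emptyset$. If $\beta=\pi$, then $v$ plays no role and we let $\Theta=\{(u,u):u\in\mathbb S\}$. In both cases $\Theta$ contains the diagonal.

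For compact $E\subset\Theta$, define
$$H(E)=\{\text{some }t\in[1,2]\text{ is a }w\text{-cone time on }[0,3]\text{ for some }w\in E\},\qquad q(E)=\mathbb P(H(E)).$$
Let $q^\circ(E)$ be the corresponding probability for strict cone times. Let
$$I(\mu)=\iint\frac{\mu(dw)\,\mu(dw')}{|w-w'|},\qquad \operatorname{Cap}(E)=\sup_\mu\frac1{I(\mu)},$$
where the supremum is over probability measures on $E$.

**Theorem 1.** *Assume (1.1), and let $\Theta'\subset\Theta$ be compact. There are constants $c,C>0$ such that, for every compact $E\subset\Theta'$,*
$$c\operatorname{Cap}(E)\le q^\circ(E)\le q(E)\le C\operatorname{Cap}(E).$$

Let $\mathcal W$ be the random set of $w\in\Theta$ for which $B$ has a $w$-cone time on some interval.

**Corollary 2.** *Assume (1.1), and let $E\subset\Theta$ be compact. Almost surely, $\mathcal W\cap E\ne\emptyset$ if and only if $\operatorname{Cap}(E)>0$, and in that case strict cone times with $w\in E$ occur in every time interval. If $\dim_HE>1$, then almost surely*
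$$\dim_H(\mathcal W\cap E)=\dim_HE-1.$$

**Corollary 3 (Burdzy's critical cone).** *Let $d\ge3$ and $\cos\alpha=1/\sqrt d$. Almost surely there are $s_1<s_2$ and $u\in\mathbb S$ such that $B_t-B_{s_1}\in\Gamma(u,\alpha)$ for all $t\in(s_1,s_2]$.*

**Corollary 4 (cut hyperplanes).** *Let $F\subset\mathbb S$ be compact. The path $B[0,1]$ has a cut hyperplane with normal in $F$ with positive probability if and only if $\operatorname{Cap}(F)>0$. For $d\ge3$, almost surely,*
$$\dim_H\{u\in\mathbb S:\langle B,u\rangle\text{ has a point of increase}\}=d-2.$$

Sets of finite length have zero capacity. Theorem 1 therefore contains the nonexistence theorems of [5], [9] and [2], and its proof uses none of them. In the plane it extends them to every critical pair of wedges in $\Theta$ rotated together.

### Method

The lower bound resembles an argument of Alexander and Eldan [1]. They prove that the Brownian convex hull is smooth by counting *discordant pairs* of approximate supporting hyperplanes. They split the path into independent pieces, for which half-space estimates give an exactly balanced count. If the two normals differ by an angle $\vartheta$, one piece is confined to a wedge, whose exponent is larger by $c\vartheta$. For fixed $\vartheta$, this makes the count tend to zero.

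We make a similar count for pairs of critical cone points, but let $\vartheta$ vary. Integrating the gain over the time separation gives
$$\int_0^1\Delta^{-1+c\vartheta}\,d\Delta=\frac1{c\vartheta},$$
which is the kernel of the capacity. We need estimates up to constants, so we use a deterministic cutoff.

The upper bound needs a further argument. We show that the law of the direction of the *first* cone time has bounded potential. The reason is that, at each scale, the path before a cone time has a chance to contain an earlier one. This chance is bounded below in terms of the unknown function $q$ itself.

Using a first-hit distribution to bound capacity is classical; see [3]. The principle that a critical point is accompanied by others at many scales also underlies [7]. Lemma 8 is a separation lemma in the spirit of Lawler [8].

## 2. Preliminaries

Write $D(x,r)$ for a closed ball. Constants $c,C$ may change from line to line and never depend on $E$. When we select a cone time and its direction, we take the lexicographically least pair in the relevant compact set. If $\beta=\pi$, all conditions involving the second cone are void, and the objects attached to it are omitted.

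### Localisation

It suffices to prove Theorem 1 when $\Theta'$ is a small compact neighbourhood $U$ of a point $(u_*,v_*)\in\Theta$. Indeed, cover $\Theta'$ by $n$ such sets. The upper bound follows by a union bound. For the lower bound, any probability measure gives mass at least $1/n$ to one of the sets.

Choose a unit vector $e\in\Gamma(u_*,\alpha)\cap\Gamma(v_*,\beta)$. Choose $U$ and $\chi,\gamma,r_0\in(0,1)$ small enough that $\alpha+r_0<\pi$ and, for $(u,v),(u',v')\in U$ and $\varphi\in[\alpha,\alpha+r_0]$,
$$D(e,\chi)\subset\Gamma(u,\alpha)\cap\Gamma(v,\beta),\tag{2.1}$$
$$\overline\Gamma(u,\varphi)+\Gamma(u',\gamma)\subset\Gamma(u,\varphi).\tag{2.2}$$
For (2.2) it is enough that $\Gamma(u',\gamma)\subset\Gamma(u,\min(\varphi,\pi-\varphi))$, since either $\Gamma(u,\varphi)$ or its complement is convex. With $K=2/\sin\gamma$, it follows that
$$\overline\Gamma(u,\varphi)+D(0,\rho)+K\rho u'\subset\Gamma(u,\varphi)\qquad(\rho>0).\tag{2.3}$$
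We arrange the same statements for $v,v',\beta$.

### Brownian motion in a cone

Let $h$ be the positive harmonic function on $\Gamma(u,\varphi)$ that vanishes on the boundary, is homogeneous of degree $p=p(\varphi)$, and has $h(u)=1$. Extend it by zero outside the cone. Hopf's lemma and Hadamard's variation formula for caps give, uniformly for $\varphi$ in compact subsets of $(0,\pi)$,
$$h(x)\asymp|x|^p\big(\varphi-\angle(x,u)\big)\ \text{ in the cone},\qquad -C\le p'(\varphi)\le-c.\tag{2.4}$$

Under $P_x$, let $X$ be Brownian motion started at $x$. Let $T$ be its exit time from the cone under discussion, and let $\sigma_\rho$ be its hitting time of radius $\rho$.

**Lemma 5.** *Consider the cone over an open subset of $\mathbb S$ whose first Dirichlet eigenvalue is at least $\lambda=p(p+d-2)$. For $k\ge0$,*
$$E_x\big[(1+|X_t|/\sqrt t)^k;\ T>t\big]\le C_k\,(|x|/\sqrt t)^p\,(1+|x|/\sqrt t)^k.$$
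*The constant is uniform over such cones and over $p$ in compact subsets of $(0,\infty)$.*

*Proof.* Take $t=1$. Spherical Brownian motion stays in the open set for time $s$ with probability at most $C\exp(-\lambda s/2)$. This follows from $L^2$ decay and the boundedness of the spherical heat kernel at time 1.

Put $R=|X|$. The Bessel law of dimension $d+2p$ has density
$$(R_1/R_0)^p\exp\Big(-\frac\lambda2\int_0^1R_s^{-2}\,ds\Big)$$
with respect to the Bessel law of dimension $d$. By the skew-product decomposition, our expectation is therefore at most
$$C|x|^pE^{(d+2p)}_{|x|}\big[(1+R_1)^kR_1^{-p}\big].$$
Now $(1+R)^kR^{-p}\le2^kR^{-p}+(1+R)^k$. The negative moment is at most its finite value for the process started at 0. The positive moment is at most $C_k(1+|x|)^k$. ∎

From now on, circular cones have half-angles in $[\alpha,\alpha+r_0]$ or $[\beta,\beta+r_0]$, so $c\le p\le2$. Let $\hat P_x$ be the $h$-transform, which has density $\mathbf 1_{\{T>t\}}h(X_t)/h(x)$ up to time $t$. Under $\hat P_x$, the process $|X|$ is a Bessel process of dimension $d+2p$, and $1/h(X)$ is a supermartingale.

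**Lemma 6.**

(a) *If $\rho\ge2|x|$, then $\hat E_x[1/h(X_{\sigma_\rho})]\le C\rho^{-p}$.*

(b) *If $\rho\ge2|x|$, or if $\rho=|x|$ and $h(x)\ge c\rho^p$, then for $b>0$,*
$$\hat P_x\big(h(X_s)\le b\rho^p\text{ for some }s\ge\sigma_\rho\big)\le Cb.$$

(c) *If $x$ is on the axis of the cone and $t\in[1/2,3]$, then $\hat E_x[h(X_t)^{-5/4}]\le C(1+|x|)^d$.*

*Proof.* (a) By the Markov property and scaling, take $|x|=1$ and $\rho=2$. The expectation equals $P_x(\sigma_2<T)/h(x)$. Away from its vertex the cone has exterior tangent balls, so the numerator is at most $C$ times the distance from $x$ to the boundary. Apply (2.4).

(b) Apply the maximal inequality to $1/h(X)$ after time $\sigma_\rho$, and use (a) when $\rho\ge 2|x|$.

(c) The expectation equals $|x|^{-p}E_x[h(X_t)^{-1/4};T>t]$. Polar coordinates and (2.4) give
$$E_y[h(X_{1/4})^{-1/4};T>1/4]\le C\int_0^\infty\rho^{d-1-p/4}\exp\big(-2(\rho-|y|)^2\big)\,d\rho\le C(1+|y|)^d.$$
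Now use the Markov property at time $t-1/4$ and Lemma 5. ∎

## 3. The lower bound: counting discordant pairs

Call a path $X$ *safe* for a circular cone if, at all times $s$ in its domain,
$$h(X_s)\ge\eta\Big(1\wedge\max_{s'\le s}|X_{s'}|\Big)^{p+1}.\tag{3.1}$$
Start $X$ on the axis at radius $\varepsilon\le1$. If (3.1) fails, then for some $\rho=2^j\varepsilon\le1$, with $j\ge0$, we have $h(X_s)<\eta(2\rho)^{p+1}$ at some time $s\ge\sigma_\rho$. By Lemma 6(b), summed over $j$, this has $\hat P$-probability at most $C\eta$. Fix $\eta>0$ with $C\eta\le1/4$.

Also $\hat P(|X_2|\le C)\ge1/2$. Undoing the $h$-transform gives
$$P(X\text{ is safe up to time }2)\ge c\varepsilon^p.$$

For $t\in[1,2]$ and $w=(u,v)\in U$, let $F_\varepsilon(t,w)$ be the event that the paths
$$\varepsilon u+B_t-B_{t-s}\quad(0\le s\le t),\qquad\varepsilon v+B_{t+s}-B_t\quad(0\le s\le3-t)$$
are safe for $\Gamma(u,\alpha)$ and $\Gamma(v,\beta)$ respectively. By (1.1), the last bound and Lemma 5,
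$$\mathbb P(F_\varepsilon(t,w))\asymp\varepsilon^2.\tag{3.2}$$

We claim that, when $\Delta=t'-t\ge\varepsilon^2$,
$$\mathbb P\big(F_\varepsilon(t,w)\cap F_\varepsilon(t',w')\big)\le C\varepsilon^4\Delta^{-1+c|w-w'|}.\tag{3.3}$$

The intersection of the caps of radius $\alpha$ about $u$ and $u'$ has measure at most that of a cap of radius $\alpha-c|u-u'|$. Among open subsets of $\mathbb S$ of given measure, caps minimise the first Dirichlet eigenvalue (the spherical Faber–Krahn inequality; see [6]). By (2.4), Lemma 5 therefore applies to $\Gamma(u,\alpha)\cap\Gamma(u',\alpha)$ with exponent $p(\alpha)+c|u-u'|$. The same holds for $v,v',\beta$.

Put $t_-=t-\Delta/2$ and $t_+=t'+\Delta/2$. Divide $[t_-,t_+]$ into four intervals of length $\Delta/2$. Let $M$ be $\varepsilon$ plus the sum of the norms of the four increments.

On the event in (3.3), inclusion (2.3) shows that
$$KMu_*+B_{t_-}-B_{t_--s}\in\Gamma(u,\alpha)\cap\Gamma(u',\alpha)\qquad(0\le s\le t_-).$$
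The analogous statement holds after $t_+$. Both outer intervals have length at least $1/2$. Given the increments on $[t_-,t_+]$, the two outer constraints thus have probability at most $CM^{2+\kappa}$, for a number $\kappa$ with $c|w-w'|\le\kappa\le1$.

The four inner pieces are independent. Read outwards from $t$ or $t'$, each starts at radius $\varepsilon$ and stays in a cone. The four exponents add up to 4. Lemma 5 now gives
$$\mathbb E[M^{2+\kappa};\text{ the four inner constraints}]\le C\Delta^{1+\kappa/2}(\varepsilon/\sqrt\Delta)^4.$$
This proves (3.3).

Let $\mu$ be a probability measure on $E$ with $I(\mu)<\infty$, and put
$$Z_\varepsilon=\varepsilon^{-2}\int_E\int_1^2\mathbf 1_{F_\varepsilon(t,w)}\,dt\,\mu(dw).$$
Then $\mathbb EZ_\varepsilon\ge c$. Use (3.2) for $\Delta<\varepsilon^2$ and (3.3) otherwise to get
$$\mathbb EZ_\varepsilon^2\le C+CI(\mu)\le C'I(\mu).$$
Hence $\mathbb P(Z_\varepsilon>0)\ge c/I(\mu)$.

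With at least this probability, $Z_{1/n}>0$ for infinitely many $n$. By compactness and continuity, there is then a pair $(t,w)\in[1,2]\times E$ whose two paths satisfy (3.1) with $\varepsilon=0$. Almost surely $B$ is constant on no interval, so the right side of (3.1) is positive for $s>0$. Thus $t$ is a strict $w$-cone time, and
$$q^\circ(E)\ge c\operatorname{Cap}(E).$$

## 4. Planting a cone time

In this section $A\subset U$ is compact. All estimates are uniform in $A$, however small $q(A)$ is.

**Lemma 7.** *Let $M=\operatorname{diam}B[0,3]$. For $x\ge1$,*
$$\mathbb P(H(A),\,M>x)\le Cq(A)\exp(-cx^2).$$

*Proof.* Call the left side $f(x)$. Divide $[1,2]$ into 16 equal cells. On $H(A)$, some cell contains a cone time on the concentric interval of three times its length. For a given cell, this event is a copy of $H(A)$ scaled in space by $1/4$.

If $M>x$, then either the path over the tripled cell has diameter greater than $x/2$, or the path over one of the two remaining intervals has diameter greater than $x/4$. The increments over the remaining intervals are independent of the copy of $H(A)$. Hence
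$$f(x)\le16f(2x)+Cq(A)\exp(-cx^2).$$
Iterate this inequality. The remainder $16^nf(2^nx)$ tends to zero, because $M$ has Gaussian tails. ∎

**Lemma 8.** *There are $\eta_0\in(0,1)$ and $M_0\ge1$ such that the following event has probability at least $q(A)/4$. We have $\operatorname{diam}B[0,3]\le M_0$, and for some $(u,v)\in A$ there is a $(u,v)$-cone time $t\in[1,2]$ on $[0,3]$ with*
$$D(B_t-B_0,\eta_0)\subset\Gamma(u,\alpha),\qquad D(B_3-B_t,\eta_0)\subset\Gamma(v,\beta).$$

*Proof.* Extend $B$ to negative times. Let $H'\subset H(A)$ be the event that some $t\in[1,2]$ is a cone time on $[-1,4]$ with direction in $A$. Splitting $[1,2]$ into halves and scaling gives $q(A)\le2\mathbb P(H')$.

Let $V$ be the event that, for some $s,s'\in[0,1]$,
$$B_{-s}-B_0\in K\eta_0u_*+\Gamma(u_*,\gamma),\qquad B_3-B_{3+s'}\in K\eta_0v_*+\Gamma(v_*,\gamma).$$
It is independent of $H(A)$. Brownian motion started at the vertex of an open cone enters that cone immediately, so $\mathbb P(V)\to1$ as $\eta_0\to0$.

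On $H'\cap V$, the required inclusions follow from (2.2) and (2.3). By Lemma 7, the event in the statement has probability at least
$$q(A)\big(\tfrac12-\mathbb P(V^c)-C\exp(-cM_0^2)\big).$$
Take $\eta_0$ small and $M_0$ large. ∎

**Lemma 9.** *For each $\kappa>0$, the following event has probability at least $c_\kappa q(A)$. We have $\sup_{s\le1}|B_s-B_0-se|\le\kappa$, and some $t\in[1/3,2/3]$ is a $w$-cone time on $[0,1]$ with $w\in A$.*

*Proof.* Fix a small $\rho>0$. Require the event of Lemma 8, scaled in space by $\rho$, on $[t_-,t_+]=[1/2,1/2+3\rho^2]$. Condition on the increments in this interval and select $(t,w)$.

The point $y=B_{t_+}-B_t$ can be joined to $\rho e$ by a curve in $D(0,M_0\rho)$ that has length at most $C\rho$ and stays at distance at least $c\rho$ from the complement of $\Gamma(v,\beta)$. To do this, move on the sphere of radius $|y|$ to the axis, then on that sphere to the ray through $e$, and then along this ray.

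Traverse the curve in time $\rho^2$, and continue with velocity $e$ until time 1. By (2.1), the continuation also stays at distance at least $c\rho$ from the complement. By the Cameron–Martin formula, $B_s-B_t$ follows this path to within $c\rho/2$ with conditional probability at least $c(\rho)>0$. Do the same, independently, backwards from $t_-$.

Then $t$ is a $w$-cone time on $[0,1]$, and $|B_s-B_t-(s-t)e|\le C\rho$ for all $s\in[0,1]$. Choose $\rho$ small in terms of $\kappa$. ∎

## 5. Producing an earlier cone time

Fix $w_0=(u_0,v_0)\in U$ and $r\in[0,r_0]$. Under $Q$, let $X$ and $Y$ be independent $h$-processes in the enlarged cones
$$\Gamma_X=\Gamma(u_0,\alpha+r),\qquad\Gamma_Y=\Gamma(v_0,\beta+r).$$
Denote their harmonic functions by $h_X,h_Y$ and their exponents by $p_X,p_Y$. The two processes will represent the past and the future of a cone time.

Let $\Lambda=2^N$, where $N$ is fixed below. For $\rho'\ge\Lambda\rho$, a **witness from $\rho$ to $\rho'$** consists of a time $s\in[\sigma^X_\rho,\sigma^X_{\Lambda\rho}]$ and a direction $(u,v)$ such that, with $z=X_s$:

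* **(W1)** $X_{s'}-z\in\overline\Gamma(u,\alpha)$ for $s\le s'\le\sigma^X_{\rho'}$;
* **(W2)** $z-X_{s'}\in\overline\Gamma(v,\beta)$ for $\sigma^X_\rho\le s'\le s$;
* **(W3)** $D(z+Y_{s'},\rho)\subset\overline\Gamma(v,\beta)$ for $\sigma^Y_\rho\le s'\le\sigma^Y_{\rho'}$;
* **(W4)** $D(z,2\rho)\subset\overline\Gamma(v,\beta)$.

The definition is scale invariant. It involves the paths only after they reach radius $\rho$.

**Lemma 10.** *There are $C_0\ge1$ and $\nu>0$ such that the following holds for all large $N$. Suppose that $|X_0|=|Y_0|=1$, that $A\subset U\cap D(w_0,\omega)$ is compact, and that $r\le2\omega$.*

*There is an event $G$, determined by the paths stopped at radius $\Lambda$, with $Q(G)\ge c_Nq(A)$. On $G$ these stopped paths determine a witness from $1$ to $\Lambda$ with direction in $A$. Given the stopped paths, the probability that it remains a witness to $\Lambda^j$ but not to $\Lambda^{j+1}$ is at most*
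$$C_0(N\omega+\Lambda^{-\nu j})\qquad(j\ge1).$$

*Proof.* Put $\kappa=\chi/15$ and $\rho_0=5/\chi$, and assume $\Lambda\ge\rho_0+3$.

*Construction of $G$.* By Lemma 6(a) and Markov's inequality, with probability at least $1/4$ both processes reach radius 2 at distance at least $c$ from the boundaries of their cones. From then on, require $X$ to do the following, taking one unit of time for each step.

1. It moves inside $\Gamma_X\cap D(0,3)$ to $D(2e,\kappa)$. It then stays within $\kappa$ of the segment $[2e,\rho_0e]$ and ends in $D(\rho_0e,\kappa)$.
2. Its increment process is of the form $B_1-B_{1-s}$, where $B$ realises the event of Lemma 9 with tolerance $\kappa/2$.
3. It stays within $3\kappa$ of the ray $\{be:b\ge\rho_0+1\}$ until it reaches radius $\Lambda$, which it does during this step.

Require $Y$ to move inside $\Gamma_Y\cap D(0,3)$ to $D(2e,\kappa)$, and then to stay within $\kappa$ of $\{be:b\ge2\}$ until it reaches radius $\Lambda$.

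For ordinary Brownian motions, these requirements have probability at least $c_Nq(A)$, by Lemma 9 and the Cameron–Martin formula. The paths stay in their cones. At radius $\Lambda$ they satisfy
$$h_X\ge c\Lambda^{p_X},\qquad h_Y\ge c\Lambda^{p_Y},\tag{5.1}$$
with $c$ independent of $N$. The $h$-transform densities are therefore bounded below, and $Q(G)\ge c_Nq(A)$.

The cone time in step 2 gives a direction $(u,v)\in A$ and a point $z$ within $2\kappa$ of $\zeta e$, where $\zeta\in[\rho_0+1/3,\rho_0+2/3]$. Conditions (W1) and (W2) hold during step 2 by construction. Every other vector that occurs in (W1)–(W4) lies either in $D(be,5\kappa)$ for some $b\ge1/3$, or in $D(be,5)$ for some $b\ge\rho_0$. By (2.1), these balls lie in both cones. So we have a witness, and $|z|\le\rho_0+2$.

*Failure of the witness.* Suppose (W1) fails at a point $x=X_{s'}$. Then $\angle(x-z,u)>\alpha$. Since $\angle(u,u_0)\le2\omega$,
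$$\alpha+r-\angle(x,u_0)\le4\omega+\pi|z|/|x|.$$
Choose $\nu\in(0,1]$ below all possible values of $p_X$ and $p_Y$. If $|x|\le2\rho$, then (2.4) gives
$$h_X(x)\le C|x|^{p_X}\min(1,\omega+|x|^{-1})\le C\rho^{p_X}(\omega+\rho^{-\nu}).$$
Let $\rho\ge\Lambda$ be a power of 2. By Lemma 6(b) and (5.1), a failure of (W1) between $\sigma^X_\rho$ and $\sigma^X_{2\rho}$ has conditional probability at most $C(\omega+\rho^{-\nu})$.

The same argument applies to (W3), with $|z|+1$ in place of $|z|$. Sum over the $N$ powers of 2 in $[\Lambda^j,\Lambda^{j+1})$. ∎

Now fix a large $N$ with $\Lambda^\nu\ge40C_0$. Then fix $\delta\in(0,r_0/2]$ with $C_0N\delta\le1/10$. For compact $E\subset U$ define
$$q_l=q\big(E\cap D(w_0,\delta/l)\big),\qquad a_l=\min(q_l,1/l),\qquad\Phi_L=\sum_{l=1}^La_l.$$

**Proposition 11.** *There is $c_1\in(0,1/2]$ with the following property. Let $0\le n_0<n$ be integers, let $r\le2\delta/n$, and let $R_l=R_0\Lambda^{-l}$ for some $R_0>0$. Start $X$ and $Y$ in $D(0,R_n)$. With probability at least*
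$$1-\exp\big(-c_1(\Phi_n-\Phi_{n_0})\big),$$
*there is a witness from $R_l$ to $R_0$ with direction in $E$, for some $l\in(n_0,n]$.*

*Proof.* Take $c_1=\min(1/2,c_N/2)$, and put $\Psi_l=\sum_{n_0<i\le l}a_i$. Let $f_l$ be the supremum, over starting points at radius $R_l$, of the probability that there is no such witness with index in $(n_0,l]$.

We show by induction that $f_l\le\exp(-c_1\Psi_l)$ for $l\le n$. This is trivial for $l\le n_0$.

For $l>n_0$, apply Lemma 10 at scale $R_l$, with $\omega=\delta/l$ and $A=E\cap D(w_0,\omega)$. A witness is created with probability $g\ge c_Na_l$. It first fails between radii $R_{l-j}$ and $R_{l-j-1}$ with conditional probability at most
$$d_j=\tfrac1{10}\big(l^{-1}+4^{-j}\big).$$
If no witness is created, restart at radius $R_{l-1}$. If it fails at stage $j$, restart at radius $R_{l-j-1}$. By the strong Markov property, the probability of finding no witness that reaches $R_0$ is at most
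$$(1-g)f_{l-1}+g\sum_{j=1}^{l-1}d_jf_{l-j-1}.\tag{5.2}$$

Since $a_i\le1/i$ and $c_1\le1/2$,
$$\exp\big(c_1(\Psi_{l-1}-\Psi_{l-j-1})\big)\le\exp\Big(\frac12\sum_{i=l-j}^{l-1}\frac1i\Big)\le\min\Big(2^j,\ 2\sqrt{\frac l{l-j}}\Big).$$
Multiplying the right side by $d_j$ and summing over $j$ gives at most $\frac1{10}(4+1)=\frac12$. By the induction hypothesis, (5.2) is at most
$$(1-g/2)\exp(-c_1\Psi_{l-1})\le\exp(-c_1\Psi_l).$$
Finally, apply the bound on $f_n$ when the two processes reach radius $R_n$. ∎

## 6. The upper bound

On $H(E)$, let $\tau$ be the first time in $[1,2]$ that is a cone time on $[0,3]$ with direction in $E$. Let $W$ be its selected direction. Define
$$\theta(\cdot)=\mathbb P(H(E),\,W\in\cdot).$$
This is a measure on $E$ of total mass $q(E)$.

**Proposition 12.** *For every compact $E\subset U$, every $w_0\in U$ and every integer $L\ge1$,*
$$\theta\big(D(w_0,\delta/L)\big)\le Cq_L\exp(-c\Phi_L).$$

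*Proof.* Set
$$m=\lfloor\Phi_L/4\rfloor,\qquad R_l=\Lambda^{m-l},\qquad\varepsilon=R_L,\qquad r=2\delta/L.$$
Since $m\le L/4$, we have $\varepsilon\le\min(\Lambda^{-1},\Lambda^{-m})$. Divide $[1,2]$ into $\varepsilon^{-2}$ cells of length $\varepsilon^2$.

**Step 1: three independent pieces.** Fix a cell $J$, and let $[t_-,t_+]$ be the concentric interval of three times its length. Let $H_J$ be the event that $J$ contains a cone time on $[t_-,t_+]$ with direction in $E\cap D(w_0,\delta/L)$. Put $M=\varepsilon+\operatorname{diam}B[t_-,t_+]$. Scaling and Lemma 7 give
$$\mathbb E[(M/\varepsilon)^k;H_J]\le C_kq_L\qquad(k\ge0).\tag{6.1}$$

Condition on the increments in $[t_-,t_+]$. Then
$$X_s=KMu_0+B_{t_-}-B_{t_--s},\qquad Y_s=KMv_0+B_{t_++s}-B_{t_+}$$
are independent Brownian motions. They run for times $t_-$ and $3-t_+$, both in $[1/2,2]$.

Suppose that $\tau\in J$ and $W\in D(w_0,\delta/L)$. Then $H_J$ holds. By (2.3), $X$ stays in $\Gamma_X$ and $Y$ stays in $\Gamma_Y$. Since $\tau$ is the first cone time, the following event also holds:
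$$\mathcal N=\{\text{no }t'\in[1,t_-]\text{ is a cone time on }[0,3]\text{ with direction in }E\}.$$

With the middle piece fixed, $\mathcal N$ is an event for $(X,Y)$. The conditional probability that both paths stay in their cones and $\mathcal N$ holds is
$$h_X(X_0)h_Y(Y_0)\,E_Q\Big[\frac{\mathbf 1_{\mathcal N}}{h_X(X_{t_-})h_Y(Y_{3-t_+})}\Big].$$
By Hölder's inequality and Lemma 6(c), this is at most
$$CM^{p_X+p_Y}(1+M)^{2d}Q(\mathcal N)^{1/5}.$$
By (1.1) and (2.4), we have $2-Cr\le p_X+p_Y\le2$. Moreover $\varepsilon^{-r}\le\Lambda^{2\delta}$, so enlarging the cones costs only a constant. The conditional probability is thus at most
$$C\varepsilon^2(M/\varepsilon)^{2d+2}\,Q(\mathcal N)^{1/5}.\tag{6.2}$$

**Step 2: an earlier cone time is likely.** Suppose that $t_--1>\Lambda^{-m}$. We claim that
$$Q(\mathcal N)\le C(M/\varepsilon)\exp(-c\Phi_L).\tag{6.3}$$
Let $k$ be the least integer with $\Lambda^k\varepsilon\ge(2K+1)M$, and put $n=L-k$. Since $\exp(c_1k)\le\Lambda^k\le CM/\varepsilon$, it suffices to prove
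$$Q(\mathcal N)\le\exp\big(-c_1(\Phi_L-2m-k)\big)+C\Lambda^{-m}.\tag{6.4}$$
If $n\le2m$, the first term is at least 1. So assume $n>2m$.

Both processes start in $D(0,R_n)$. Apply Proposition 11 with $n_0=2m$, and note that $\Phi_n-\Phi_{2m}\ge\Phi_L-2m-k$. Outside an event whose probability is at most the first term of (6.4), there is a witness $(s,w)$ from $R_l$ to $R_0$, with $w\in E$ and $2m<l\le n$.

Outside a further event of probability at most $C\Lambda^{-m}$, we also have
$$\sigma^X_{\Lambda^{-m}}\le\Lambda^{-m},\qquad\sigma^X_{R_0}\ge3,\qquad\sigma^Y_{R_0}\ge3.$$
This follows from the Bessel estimate $E\sigma_\rho\le\rho^2/2$ and from Doob's inequality for $|X|^2$ and $|Y|^2$.

Put $t'=t_--s$ and $z=X_s$. Since $s\le\sigma^X_{R_{2m}}\le\Lambda^{-m}$, we have $t'\in[1,t_-]$. We check that $t'$ is a $w$-cone time on $[0,3]$.

* For $s\le s'\le t_-$, we have $B_{t'}-B_{t_--s'}=X_{s'}-z$. Use (W1).
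* For $0\le s'\le s$, we have $B_{t_--s'}-B_{t'}=z-X_{s'}$. Use (W4) before $X$ reaches radius $R_l$, and (W2) afterwards.
* For $t''\in[t_-,t_+]$, we have $B_{t''}-B_{t'}\in D(z,(K+1)M)$. Use (W4).
* For $0\le s'\le3-t_+$, we have $B_{t_++s'}-B_{t'}\in D(z+Y_{s'},(2K+1)M)$. Use (W4) before $Y$ reaches radius $R_l$, and (W3) afterwards.

So $\mathcal N$ fails. This proves (6.4), and hence (6.3).

**Step 3: summing over cells.** By (6.1)–(6.3), each cell with $t_--1>\Lambda^{-m}$ contributes at most $C\varepsilon^2q_L\exp(-c\Phi_L)$.

There are at most $3\Lambda^{-m}\varepsilon^{-2}$ other cells. By (6.1) and (6.2), each contributes at most $C\varepsilon^2q_L$. Since $\Lambda^{-m}\le C\exp(-c\Phi_L)$, summing proves the proposition. ∎

### Completion of the proof of Theorem 1

First apply Proposition 12 to the set $E_0=U\cap D(w_0,\delta/L)$. For this set, the left side equals $q(E_0)$, and so does $q_l$ for every $l\le L$. If $q(E_0)>0$, we obtain
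$$\sum_{l=1}^L\min\big(q(E_0),1/l\big)\le C.$$
When $Lq(E_0)>2$, the sum is at least $\log(Lq(E_0)/2)$. Hence $q(E_0)\le C/L$.

Now let $E\subset U$ be any compact set. By monotonicity, $q_L\le C/L$ for all $L$, and so $q_L\le Ca_L$. A second application of Proposition 12 gives
$$\sum_{L\ge1}\theta\big(D(w_0,\delta/L)\big)\le C\sum_{L\ge1}(\Phi_L-\Phi_{L-1})\exp(-c\Phi_L)\le C\int_0^\infty\exp(-cx)\,dx.$$
We also have
$$\frac\delta{|w-w_0|}\le1+\#\{L\ge1:|w-w_0|\le\delta/L\}.$$
It follows that
$$\int\frac{\theta(dw)}{|w-w_0|}\le C\qquad\text{for every }w_0\in U.$$
If $q(E)>0$, the probability measure $\theta/q(E)$ therefore has energy at most $C/q(E)$. Thus $q(E)\le C\operatorname{Cap}(E)$. Together with Section 3, this proves Theorem 1. ∎

## 7. Proofs of the corollaries

**Corollary 2.** For an interval $J$ with rational endpoints, let $\mathcal W_J$ be the set of $w\in\Theta$ that have a cone time on $J$ in the closed middle third of $J$. Each $\mathcal W_J$ is closed in $\Theta$ and meets $E$ with probability $q(E)$. Also $\mathcal W=\bigcup_J\mathcal W_J$.

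If $\operatorname{Cap}(E)=0$, then $\mathcal W\cap E$ is therefore almost surely empty. If $\operatorname{Cap}(E)>0$, take infinitely many disjoint subintervals of a given rational interval. Independently, each contains a strict cone time with probability at least $q^\circ(E)>0$. This proves the first assertion.

Suppose now that $\dim_HE>1$. For compact $F\subset E$, Theorem 1 gives $q(F)\le C\operatorname{diam}F$. Given $s>\dim_HE$, cover $E$ by compact subsets $F_i$ with $\sum_i(\operatorname{diam}F_i)^s$ arbitrarily small. Then
$$\mathbb E\sum_i(\operatorname{diam}F_i)^{s-1}\mathbf 1_{\{\mathcal W_J\cap F_i\ne\emptyset\}}\le C\sum_i(\operatorname{diam}F_i)^s.$$
This gives $\dim_H(\mathcal W\cap E)\le\dim_HE-1$.

For the reverse inequality, fix $0<g<\dim_HE-1$. Let $\Pi$ be an independent dyadic fractal percolation, with retention probability $2^{-g}$, in a cube of $\mathbb R^{2d}$ containing $E$. We use two consequences of Hawkes's theorem [10, Theorem 9.5]:

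* $\Pi$ almost surely misses any fixed closed set of dimension less than $g$;
* $\dim_H(\Pi\cap E)>1$ with positive probability.

On the latter event, $\operatorname{Cap}(\Pi\cap E)>0$ by Frostman's lemma, so $\mathcal W$ meets $\Pi\cap E$ almost surely. By Fubini's theorem, for almost every Brownian path, $\Pi$ meets $\mathcal W\cap E$ with positive probability. Hence some $\mathcal W_J\cap E$ has dimension at least $g$. Let $g\uparrow\dim_HE-1$. ∎

**Corollary 3.** Take $\beta=\pi$ and $E=\{(u,u):u\in\mathbb S\}$. This set has dimension $d-1>1$, so it has positive capacity. Apply Corollary 2 to the Brownian motion $B_1-B_{1-t}$ on $[0,1]$. ∎

**Corollary 4.** Take $\alpha=\beta=\pi/2$ and $E=\{(u,u):u\in F\}$, so that $\operatorname{Cap}(E)=\sqrt2\operatorname{Cap}(F)$. If this capacity is positive, Theorem 1 and scaling give a cut hyperplane of $B[0,1]$ with positive probability. If it is zero, Corollary 2 excludes even local ones. The dimension formula is Corollary 2 with $F=\mathbb S$. ∎
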